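\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[The Thomas-Yau-Joyce conjecture for symmetric spheres]{The Thomas-Yau-Joyce Conjecture for Symmetric Spheres and Level Sets of Harmonic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a graph with fixed endpoints move by curve shortening in a slit strip carrying an area form. We show that the motion continues uniquely past the times when the graph runs into the tip of a slit, provided each tip records the area the graph would have swept. A Kempf-Ness functional then forces convergence to a chain of straight segments. As an application we treat the Lagrangian mean curvature flow of almost calibrated $O(n)$-invariant spheres in Milnor fibers, for every $n\geq2$. The flow continues for all time, with necks pinching and reopening, and converges to a chain of special Lagrangians determined by the isotopy class of the initial arc. For these spheres this proves the Thomas-Yau conjecture, and the long time existence and convergence predicted by Joyce.
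\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of Lagrangian mean curvature flow for $O(n)$-invariant spheres in Milnor fibers. The symmetry reduces the holomorphic volume form to the differential of a function $w$ of one complex variable. Special Lagrangians become level curves of the harmonic functions ${\rm Im}(e^{-i\phi}w)$, and the flow becomes a motion of curves, which breaks down when a curve reaches a critical point of $w$. We are therefore led to a problem about graphs in the plane.

We begin with this problem. Fix $w_a=a+iy_a$ and $w_b=b+iy_b$ with $a<b$, a finite set $E\subset(a,b)$, and for each $e\in E$ a closed interval $I_e\neq\mathbb R$ with non-empty interior. Set
$$D:=\{x+iy\,|\,a<x<b,\ \text{and}\ y\in{\rm int}\,I_e\ \text{if}\ x=e\in E\}.$$
This is a strip with finitely many vertical rays removed. We call the tips $w_j$ of the rays {\it critical points}. Let $m$ be a smooth positive function on $D$ which is integrable, and bounded away from zero, on each bounded subset. It may blow up at the critical points.

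Let $\mathcal M$ be the set of Lipschitz functions $f:[a,b]\to\mathbb R$ with $f(a)=y_a$, $f(b)=y_b$ and $f(e)\in I_e$ for $e\in E$, whose angle $\theta:=\arctan f_x$ has bounded variation. We call $f$ {\it regular} if its graph contains no critical point. Our equation is
\begin{equation}\label{flow}
m(x,f)\,\partial_tf=\partial_x\theta.
\end{equation}
Its stationary solutions are straight lines, the level sets of ${\rm Im}(e^{-i\phi}w)$ for $w=x+iy$.

\begin{question}\label{q}
Is there a canonical way to continue a solution of \eqref{flow} after it reaches a critical point? If so, can its limit be predicted from the positions of $w_a$, $w_b$ and the $w_j$?
\end{question}

Our approach comes from Jacob's work \cite{Ja} on the mirror equation, the deformed Hermitian-Yang-Mills equation, under Calabi symmetry. There a solution is a level curve of a harmonic polynomial ${\rm Im}\,w$, the admissible curves are those along which ${\rm Re}\,w$ increases, and stability is decided by the position of the endpoints and the critical points. A Kempf-Ness functional, which decreases as an admissible curve is pushed toward the level curve, connects stability with existence. We carry this scheme over to the Lagrangian flow. The main addition is that curves may now rest on critical points, and the functional is extended to such curves.

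For a critical point $w_j$ put $Z_j'=w_j-w_a$ and $Z_j''=w_b-w_j$, with arguments in $(-\frac\pi2,\frac\pi2)$. Let $\epsilon_j=1$ if $w_j$ is the lower end of an interval $I_e$, and $\epsilon_j=-1$ if it is the upper end.

\begin{definition}\label{stab}
The data $(D,w_a,w_b)$ is {\it stable} if $\epsilon_j(\arg Z_j''-\arg Z_j')>0$ for every $j$. It is {\it semistable} if the same holds with $\geq$, and {\it unstable} otherwise.
\end{definition}

Equation \eqref{flow} says that the graph sweeps out $m$-area over an interval at a rate equal to the change of $\theta$ across the interval. When the graph has a corner at a critical point, we keep this law by storing area at that point. The graph may leave only after the stored area has been returned. Write $[\theta]_e=\theta(e^+)-\theta(e^-)$.

\begin{definition}\label{flowdef}
A {\it state} is a pair $(f,\kappa)\in\mathcal M\times\mathbb R^E$ such that
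\begin{equation}\label{state}
\kappa_e\,(f(e)-y)\geq0\qquad\text{for all }e\in E,\ y\in I_e.
\end{equation}
A {\it flow} is a family of states, for $t$ in an interval $[0,T)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $f$ is continuous in $(x,t)$, and $\sup|f_x|$ and the variation of $\theta(\cdot,t)$ are bounded on compact time intervals;
\item $f$ is smooth and solves \eqref{flow} wherever $t>0$ and $x+if(x,t)\in D$;
\item $\kappa_e(t)=\kappa_e(0)+\int_0^t[\theta]_e\,ds$ for each $e\in E$.
\end{enumerate}
\end{definition}

Thus $\kappa_e>0$ only if $f(e)=\max I_e$, and $\kappa_e<0$ only if $f(e)=\min I_e$. The {\it distance} between two states is the $m$-area between their graphs plus $\sum_e|\kappa_e-\tilde\kappa_e|$.

\begin{theorem}\label{exist}
For every regular $f_0\in\mathcal M$ there is a unique flow on $[0,\infty)$ starting at $(f_0,0)$. Its angle stays between $\inf\theta_0$ and $\sup\theta_0$. The distance between any two flows is non-increasing in time.
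\end{theorem}

Let $f_*$ be the element of $\mathcal M$ whose graph is shortest, and let $\theta_*$ be its angle. We will see that this graph is a polygon with corners only at critical points. In Section \ref{KN} we use a Kempf-Ness functional to complete the answer to Question \ref{q}.

\begin{theorem}\label{conv}
The flow of Theorem \ref{exist} converges uniformly to $f_*$ as $t\to\infty$. If $\mathcal A$ is the $m$-area between the graphs of $f_0$ and $f_*$, then $|\kappa_e(t)-t[\theta_*]_e|\leq\mathcal A$ for all $e$ and $t$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item In the semistable case the limit is the segment from $w_a$ to $w_b$. In the stable case $f(\cdot,t)$ is also regular for all large $t$.
\item In the unstable case $f_*$ has a corner. The graph passes through the corner over $e$ for all $t>\mathcal A/|[\theta_*]_e|$.
\end{enumerate}
\end{theorem}

We now turn to the geometry. Let $X$ be a K\"ahler manifold with K\"ahler form $\omega$ and holomorphic volume form $\Omega$. On an oriented Lagrangian $L$ we have $\Omega|_L=e^{i\theta}|\Omega|\,{\rm vol}_L$. We say $L$ is {\it special} if $\theta$ is constant, and {\it almost calibrated} if $\theta$ lifts to a real function of oscillation less than $\pi$. We consider the flow
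\begin{equation}\label{LMCF}
\partial_tF=J\nabla\theta.
\end{equation}
When $|\Omega|$ is constant, so that $\omega$ is Ricci-flat, this is mean curvature flow. In general it is the modified flow of \cite{TY,B}. For almost calibrated Lagrangians, the conjectures of Thomas-Yau and Joyce can be summarized as follows.

\begin{conjecture}[Thomas-Yau \cite{TY}, Joyce \cite{Jo}]\label{conj}
Let $L_0$ be a compact almost calibrated Lagrangian.
\begin{enumerate}[label=(\alph*)]
\item Suppose that no graded connect sum $L'\#L''$ Hamiltonian isotopic to $L_0$ has the phases of both $\int_{L'}\Omega$ and $\int_{L''}\Omega$ in $(\inf\theta,\sup\theta)$. Alternatively, suppose $\int_{L_0}|\Omega|\leq|\int_{L'}\Omega|+|\int_{L''}\Omega|$ for all such sums. Then the flow is smooth for all time and converges to a special Lagrangian.
\item If $L_0$ has unobstructed Floer cohomology, the flow can be continued for all time by surgeries, which include pinching and opening necks. It converges to a union of special Lagrangians representing the Harder-Narasimhan factors of $L_0$.
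\end{enumerate}
\end{conjecture}

The test case proposed in \cite{TY}, following Shapere-Vafa \cite{SV}, is the Milnor fiber
$$X=\{(u,z)\in\mathbb C^n\times\mathbb C\,|\,u_1^2+\cdots+u_n^2=P(z)\},\qquad\Omega=\frac{2c\,du_1\wedge\cdots\wedge du_n}{P'(z)},$$
where $P$ is a polynomial with simple roots and $|c|=1$. An embedded arc $\gamma$ that joins two roots and misses the others determines the $O(n)$-invariant sphere
$$L_\gamma=\{(s\sigma,z)\,|\,z\in\gamma,\ s^2=P(z),\ \sigma\in S^{n-1}\subset\mathbb R^n\}.$$
We call $L_\gamma$ a {\it symmetric sphere} when it is smooth. In Section \ref{geom} we attach to each almost calibrated symmetric sphere a slit strip $D$ and a regular function $f_0$. The critical points correspond to decompositions $L'\#L''$, with periods proportional to $Z_j'$ and $Z_j''$. We say the sphere is stable or unstable according to Definition \ref{stab}.

\begin{theorem}\label{main}
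Let $n\geq2$, let $\omega$ be any $O(n)$-invariant K\"ahler form on $X$, and let $L_0=L_{\gamma_0}$ be an almost calibrated symmetric sphere. Let $L_t$, $t\geq0$, be the Lagrangians lying over the flow of Theorem \ref{exist}.
\begin{enumerate}[label=(\roman*)]
\item Up to its first singular time, the smooth solution of \eqref{LMCF} equals $L_t$. There is a closed nowhere dense set $\mathcal T\subset(0,\infty)$ such that, on each interval of its complement, $L_t$ is a chain of smooth spheres solving \eqref{LMCF}. Consecutive spheres meet transversely at a pole.
\item As $t\to\infty$, $L_t$ converges to a chain $L_*$ of special Lagrangian spheres, in Hausdorff distance and smoothly away from the double points of $L_*$. The chain depends only on $\Omega$ and the isotopy class of $\gamma_0$. If no two consecutive spheres of $L_*$ have the same phase, then $\mathcal T$ is bounded and each sphere converges smoothly and exponentially fast.
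\item If $L_0$ is stable, then $L_*$ is a single sphere, and so is $L_t$ for large $t$. If $L_0$ is unstable, a singularity forms no later than $\mathcal A/\max_e|[\theta_*]_e|$.
\item Under either hypothesis of Conjecture \ref{conj}(a), $\mathcal T$ is empty and the flow converges smoothly to a special Lagrangian sphere.
\item For $P=z^3-1$ and every $n\geq2$ there is a stable $L_0$ whose flow pinches a neck in finite time and later reopens it.
\end{enumerate}
\end{theorem}

The flow stays in a compact set that does not depend on $\omega$. So the theorem describes the ordinary mean curvature flow whenever $|\Omega|$ is constant on that set.

Thomas-Yau \cite{TY} proved a version of (iv) for the modified flow, assuming their phase condition and also that $\theta$ oscillates by less than $2\pi/3$. For $n=2$, Lotay-Oliveira proved the Thomas-Yau conjecture for circle-invariant Lagrangians in Gibbons-Hawking spaces \cite{LO1}. Using the work of Lotay-Schulze-Sz\'ekelyhidi \cite{LSS}, they then continued the flow by cutting it at each neck pinch, and proved convergence to a chain of special Lagrangians \cite{LO2}. Part (v) shows that cutting alone can lead to a chain other than $L_*$. To our knowledge, the continuation through singularities is new for $n\geq3$, and its uniqueness and the reopening of necks are new for all $n\geq2$. For the local form of equivariant singularities see Wood \cite{W}, and for other recent work on the conjectures see Stoppa \cite{St1,St2}. The first of Stoppa's papers also works with the Calabi ansatz.

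The chain $L_*$ lies over the flat geodesic in the class of $\gamma_0$. Such geodesics describe Harder-Narasimhan filtrations for the stability conditions of \cite{T,I,HKK}. Rule (iii) of Definition \ref{flowdef} is Joyce's law \cite{Jo} for the valuation of the bounding cochain at a double point. These facts motivate our definitions, but the proofs use no Floer theory. We do not prove that $\mathcal T$ is discrete, nor do we identify the blow-ups at times in $\mathcal T$. These parts of Joyce's program are not settled here.

Section \ref{prelim} describes $f_*$ and records a local estimate. Theorem \ref{exist} is proved in Sections \ref{uniq} and \ref{existence}, and Theorem \ref{conv} in Section \ref{KN}. Section \ref{geom} treats the Milnor fibers and contains the proof of Theorem \ref{main}.

\section{Preliminary results}\label{prelim}

We first describe the expected limit.

\begin{lemma}\label{taut}
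There is a unique $f_*\in\mathcal M$ with shortest graph. It is linear on each component of $(a,b)\setminus E$, and
\begin{equation}\label{corner}
[\theta_*]_e\,(f_*(e)-y)\geq0\qquad\text{for all }e\in E,\ y\in I_e.
\end{equation}
The graph is the segment from $w_a$ to $w_b$ exactly in the semistable case, and $f_*$ is regular exactly in the stable case.
\end{lemma}

\begin{proof}
Replacing $f$ by the piecewise linear function with the same values on $E$ shortens the graph, unless $f$ already has this form. The length of such a polygon is a proper, strictly convex function of $(f(e))_e\in\prod_eI_e$, so there is a unique minimizer. The derivative of the length with respect to $f(e)$ is $-[\sin\theta]_e$, and $[\sin\theta]_e$ has the sign of $[\theta]_e$. This gives \eqref{corner}. In particular corners occur only at critical points.

The inequality $\epsilon_j(\arg Z_j''-\arg Z_j')>0$ says that the segment from $w_a$ to $w_b$ passes strictly on the permitted side of $w_j$. So the segment belongs to $\mathcal M$ exactly in the semistable case, and is regular exactly in the stable case. A regular $f_*$ has no corners, so its graph is this segment.
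\end{proof}

Comparing \eqref{corner} with \eqref{state}, we see that
\begin{equation}\label{soliton}
f(\cdot,t)=f_*,\qquad\kappa_e(t)=t[\theta_*]_e
\end{equation}
is a flow. Next, differentiating \eqref{flow} shows that the slope $v=f_x$ of a smooth solution satisfies
\begin{equation}\label{slope}
\partial_tv=\partial_x(\lambda\,\partial_xv),\qquad\lambda=\frac1{m(x,f)(1+v^2)}.
\end{equation}

\begin{lemma}\label{interior}
Let $f$ be a smooth solution of \eqref{flow} on a rectangle in the $(x,t)$ plane. Suppose $|f_x|\leq K$ and the graph stays in a fixed compact subset of $D$. Then all derivatives of $f$ are bounded on smaller rectangles, by constants independent of $f$.
\end{lemma}

\begin{proof}
The coefficient $\lambda$ lies between two positive constants, so the De Giorgi-Nash theorem gives a H\"older bound for $v$. The equation $f_t=\lambda f_{xx}$ then has H\"older coefficients, and the Schauder estimates apply repeatedly. Both results can be found in \cite{LSU}.
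\end{proof}

\section{Uniqueness and the distance between flows}\label{uniq}

The following is a version of the classical $L^1$ contraction for nonlinear diffusion. The point is that the stored areas enter with the correct sign.

\begin{proposition}\label{contract}
The distance between two flows $(f,\kappa)$ and $(\tilde f,\tilde\kappa)$ is non-increasing. In particular a flow is determined by its initial state.
\end{proposition}

\begin{proof}
Set $g=f-\tilde f$, $h=\theta-\tilde\theta$ and $k_e=\kappa_e-\tilde\kappa_e$. For $x\notin E$ let
$$G(x,t)=\int_{\tilde f(x,t)}^{f(x,t)}m(x,y)\,dy.$$
The distance is $N=\int_a^b|G|\,dx+\sum_e|k_e|$. Note that $G$ has the sign of $g$ and $h$ has the sign of $g_x$. Adding two instances of \eqref{state} gives $k_e\,g(e)\geq0$.

By Definition \ref{flowdef} we have $\partial_tG=h_x$ for $x\notin E$, and $k_e'=[h]_e$ for almost every $t$. The variation of $h(\cdot,t)$ is locally bounded in $t$. So $N$ is locally Lipschitz, and for almost every $t$
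$$N'=\int_a^b{\rm sign}(g)\,h_x\,dx+\sum_e{\rm sign}(k_e)\,[h]_e,$$
where ${\rm sign}(0)=0$. For almost every $t$ with $k_e(t)=0$ we have $[h]_e=k_e'=0$. So whenever $g(e)\neq0$ we may replace ${\rm sign}(k_e)$ by ${\rm sign}(g(e))$.

We now group the terms according to the components $(\alpha,\beta)$ of the set $\{g\neq0\}$. If $\varsigma$ is the sign of $g$ on such a component, its terms add up to $\varsigma(h(\beta^-)-h(\alpha^+))$. Since $g(\alpha)=g(\beta)=0$, the one-sided derivatives of $g$ give $\varsigma h(\alpha^+)\geq0$ and $\varsigma h(\beta^-)\leq0$. Therefore
$$N'\leq-\sum_{(\alpha,\beta)}\big(|h(\alpha^+)|+|h(\beta^-)|\big)+\sum_{e\in E,\ g(e)=0}\big(|h(e^+)|+|h(e^-)|\big).$$
If $g(e)=0$ and $h(e^+)\neq0$, then $g$ has a non-zero right derivative at $e$, so $e$ is the left endpoint of a component. The same holds on the other side. Thus every non-zero term in the second sum is cancelled by a term in the first, and $N'\leq0$.
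\end{proof}

\section{Existence in the space of graphs}\label{existence}

To construct a flow we fill in the slits with a large amount of area, solve the resulting smooth problem, and pass to a limit.

\begin{proof}[Proof of Theorem \ref{exist}]
By Proposition \ref{contract} it remains to prove existence and the bound on the angle. Let $K=\sup|f_0'|$, and let $V$ be the variation of $f_0'$. Fix a compact rectangle $R=[a,b]\times[-M,M]$ containing every $K$-Lipschitz graph through $w_a$.

Choose smooth functions $0\leq\chi_k\leq1$ with compact support in $D$, such that $\chi_k=1$ on any given compact subset of $D$ for large $k$. Let $\eta_k\geq0$ be smooth, with integral one and support in $(-\frac1k,\frac1k)$. Let $\tau_e\geq0$ be smooth and vanish exactly on $I_e$. Define
$$m_k^0=\chi_km+1-\chi_k,\qquad m_k=m_k^0+k\sum_e\eta_k(x-e)\tau_e(y).$$
Then $m_k\geq c_0>0$ on $R$, and $m_k^0\to m$ in $L^1(R)$. On any compact subset of $D$ we have $m_k=m$ for large $k$.

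Extend $f_0$ by point reflection through its endpoints and mollify with an even kernel. This gives smooth functions $f_0^k\to f_0$ with the same boundary values, whose second derivatives vanish at $a$ and $b$. Their slopes lie between $\inf f_0'$ and $\sup f_0'$ and have variation at most $V$. Let $f^k$ solve \eqref{flow} with density $m_k$, initial value $f_0^k$ and fixed boundary values, and let $\theta^k$ be its angle.

At $x=a,b$ we have $\partial_tf^k=0$, hence $\partial_x\theta^k=0$. The maximum principle for \eqref{slope} now keeps the slope within its initial range. With this gradient bound, the solution exists for all time by the standard theory in one space variable \cite[Chapter VI]{LSU}. The function $q=\partial_x\theta^k$ vanishes at $a$ and $b$ and satisfies
$$\partial_tq=\partial_x\big(\cos^2\theta^k\;\partial_x(q/m_k)\big),$$
with $m_k$ evaluated on the graph. Integrating over the intervals on which $q$ has one sign shows that $\int|q|\,dx$ is non-increasing. Thus
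\begin{equation}\label{BV}
\int_a^bm_k\,|\partial_tf^k|\,dx=\int_a^b|\partial_x\theta^k|\,dx\leq V.
\end{equation}
A $2K$-Lipschitz function $g$ with $g(a)=0$ satisfies $\sup g^2\leq 4K\int|g|$. So \eqref{BV} gives
\begin{equation}\label{holder}
\sup_x|f^k(x,t)-f^k(x,s)|^2\leq 4KV|t-s|/c_0.
\end{equation}
A subsequence therefore converges locally uniformly to a function $f$. It satisfies \eqref{holder} and the bound on the angle, and $\theta(\cdot,t)$ has variation at most $V$. By Lemma \ref{interior}, the convergence is smooth wherever $t>0$ and $x+if\in D$, so \eqref{flow} holds there.

Next we check that $f(e,t)\in I_e$. By \eqref{BV}, the $m_k$-area between the graphs of $f_0^k$ and $f^k(\cdot,t)$ is at most $Vt$. Since $f_0$ is regular, $f_0^k(x)\in I_e$ for $|x-e|<\frac1k$ and $k$ large. If $f(e,t)$ lay outside $I_e$, the term $k\eta_k\tau_e$ would make this area tend to infinity, a contradiction.

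Finally, define $\kappa_e(t)=\int_0^t[\theta]_e\,ds$. We must verify \eqref{state}. For small $\delta>0$ and large $k$, integrating the equation over $(e-\delta,e+\delta)\times(0,t)$ gives
$$S_k(\delta)+B_k=\int_0^t\big(\theta^k(e+\delta,s)-\theta^k(e-\delta,s)\big)\,ds.$$
Here $S_k(\delta)$ and $B_k$ are the signed areas from the graph of $f_0^k$ to that of $f^k(\cdot,t)$ over $(e-\delta,e+\delta)$, for the densities $m_k^0$ and $k\eta_k\tau_e$ respectively. The number $B_k$ does not depend on $\delta$. As $k\to\infty$, $S_k(\delta)$ converges to the corresponding signed $m$-area, which tends to zero with $\delta$. Letting $k\to\infty$ and then $\delta\to0$, bounded convergence gives $B_k\to\kappa_e(t)$.

If $f(e,t)$ is not the upper end of $I_e$, then $B_k\leq0$ for large $k$, because $\tau_e$ vanishes on $I_e$. If it is not the lower end, then $B_k\geq0$ for large $k$. This is \eqref{state}.
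\end{proof}

\section{The Kempf-Ness functional and stability}\label{KN}

We now introduce the functional which drives the flow to its limit.

\begin{definition}
For a state $(f,\kappa)$ set
$$\mathcal J(f,\kappa)=\int_a^b\int_{f_*(x)}^{f(x)}(y-f_*(x))\,m(x,y)\,dy\,dx+\sum_e\kappa_e\,(f(e)-f_*(e)).$$
\end{definition}

The first term is non-negative, and so is the second by \eqref{state}. In the semistable case $y-f_*(x)$ is a harmonic function that vanishes on the segment from $w_a$ to $w_b$. The first term is then the counterpart of the Kempf-Ness functional of \cite{Ja}, and of Solomon's functional \cite{So} on symmetric Lagrangians. Measuring height from $f_*$ lets us treat the unstable case at the same time.

\begin{proposition}\label{decrease}
Along a flow $\mathcal J$ is locally Lipschitz, and for almost every $t$
$$\frac{d\mathcal J}{dt}\leq-\int_a^b(\theta-\theta_*)(\tan\theta-\tan\theta_*)\,dx.$$
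\end{proposition}

\begin{proof}
Put $g=f-f_*$. By \eqref{flow} the first term of $\mathcal J$ has derivative $\int g\,\theta_x\,dx$, the integral being over $(a,b)\setminus E$. When $\kappa_e\neq0$, the value $f(e)$ is the endpoint of $I_e$ selected by the sign of $\kappa_e$. So $\kappa_e\,g(e)$ is a piecewise linear function of $\kappa_e$. Since $\kappa_e'=0$ almost everywhere on $\{\kappa_e=0\}$, its time derivative is $g(e)[\theta]_e$ almost everywhere. Adding the terms and using $g(a)=g(b)=0$, we find
$$\frac{d\mathcal J}{dt}=\int_{(a,b)}g\,d\theta=-\int_a^b\theta\,g_x\,dx=-\int_a^b(\theta-\theta_*)\,g_x\,dx+\sum_e[\theta_*]_e\,g(e).$$
The last sum is non-positive by \eqref{corner} with $y=f(e)$. Since $g_x=\tan\theta-\tan\theta_*$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
The slopes of $f$ are bounded for all time, so Proposition \ref{decrease} gives $c_1>0$ with
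\begin{equation}\label{dissipation}
\frac{d\mathcal J}{dt}\leq-c_1\int_a^b(f-f_*)_x^2\,dx.
\end{equation}
Because $\mathcal J\geq0$, the function $t\mapsto\sup_x|f-f_*|^2$ is integrable on $[0,\infty)$. It is uniformly continuous by \eqref{holder}, so it tends to zero.

Next apply Proposition \ref{contract} to our flow and the flow \eqref{soliton}. Their initial distance is $\mathcal A$, so $|\kappa_e(t)-t[\theta_*]_e|\leq\mathcal A$.

Part (i) follows from uniform convergence and Lemma \ref{taut}. In the unstable case the same lemma shows that $f_*$ has a corner. If $[\theta_*]_e\neq0$ and $t>\mathcal A/|[\theta_*]_e|$, then $\kappa_e(t)$ has the sign of $[\theta_*]_e$. By \eqref{state} and \eqref{corner}, $f(e,t)$ and $f_*(e)$ are then the same endpoint of $I_e$. This proves (ii).
\end{proof}

\section{Lagrangian mean curvature flow on Milnor fibers}\label{geom}

We first reduce \eqref{LMCF} to \eqref{flow}. The reduction to curves goes back to \cite{SV,TY}, and the foliation by level curves of ${\rm Re}\,w$ was used by Solomon-Yuval \cite{SY} to construct geodesics of positive Lagrangians. We give the details, since $\omega$ is arbitrary.

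The fixed set of the subgroup $O(n-1)$ is the complex curve $Y=\{s^2=P(z)\}$, embedded in $X$ by $u=(s,0,\dots,0)$. At a point of $Y$ with $s\neq0$ we have $TX=TY\oplus\mathbb C^{n-1}$. By $O(n-1)$-invariance the splitting is orthogonal, and the metric on $\mathbb C^{n-1}$ is a multiple of the standard one. The $O(n)$-orbit has tangent space $s\mathbb R^{n-1}$, which is therefore isotropic. Hence $L_\gamma$ is Lagrangian for every $\gamma$. Substituting $u=s\sigma$ in the formula for $\Omega$ gives
$$\Omega|_{L_\gamma}=dw\wedge{\rm vol}_{S^{n-1}},\qquad dw=c\,s^{n-2}dz=c\,P(z)^{\frac{n-2}2}dz.$$
So the Lagrangian angle is the argument of $dw$ along $\gamma$. For even $n$, $w$ is a polynomial in $z$, and the special symmetric spheres lie over level sets of harmonic polynomials.

Write $w=x+iy$ and $\omega|_Y=m\,dx\wedge dy$. The function $m$ is invariant under $s\mapsto-s$, so it is a smooth positive function of $z$ away from the roots. Near a root, $s$ is a coordinate on $Y$. If $w_0$ is the value of $w$ there, then $w-w_0=\zeta^n$ for an odd holomorphic coordinate $\zeta=\zeta(s)$. Consequently
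\begin{equation}\label{cone}
C^{-1}|w-w_0|^{\frac2n-2}\leq m\leq C|w-w_0|^{\frac2n-2}
\end{equation}
near the root. The metric $|dw|^2$ on the $z$-plane is complete and flat, with cone angle $n\pi$ at each root.

Since $\theta$ is $O(n)$-invariant, $J\nabla\theta$ is tangent to $Y$ along $Y\cap L_\gamma$. The metric on $Y$ is $m|dw|^2$. So if $w(\gamma)$ is the graph of $f$, equation \eqref{LMCF} becomes \eqref{flow}.

Now let $L_0=L_{\gamma_0}$ be almost calibrated. Changing $c$, we may assume $|\theta|<\frac\pi2$. Then $w$ maps $\gamma_0$ to the graph of a function $f_0:[a,b]\to\mathbb R$. Its angle has bounded variation, because $\theta$ is smooth on $L_0$.

\begin{lemma}\label{strip}
There is a slit strip $D$ containing the interior of this graph, such that $w^{-1}$ extends to an injective holomorphic map from $D$ to the complement of the roots. The critical points and endpoints correspond to roots, and \eqref{cone} holds near them. The function $m$ is integrable, and bounded away from zero, on bounded subsets of $D$.
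\end{lemma}

\begin{proof}
The level curves of ${\rm Re}\,w$ form the vertical foliation of the quadratic differential $c^2P^{n-2}dz^2$, and $\gamma_0$ is transverse to it. The differential has no poles in the plane. By Teichm\"uller's lemma \cite[\S14]{Str}, no leaf is closed and no leaf meets $\gamma_0$ twice.

Follow the leaf through the point of $\gamma_0$ over $x\in(a,b)$ in both directions, until it reaches a root. This defines $w^{-1}(x+iy)$ for $y$ in an open interval, which is all of $\mathbb R$ unless a root is reached. Each root emits $n$ leaves, so a root is reached only for $x$ in a finite set $E$. This defines $D$ and an injective local isometry $w^{-1}$. A slit disc about a critical point, or a half disc about an endpoint, is mapped to a sector at a root, and so \eqref{cone} holds there.

A bounded subset of $D$ has relatively compact image, which has finite area. On this image $m$ is bounded away from zero, since $m$ tends to infinity at the roots.
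\end{proof}

Theorem \ref{exist} now gives a flow $(f,\kappa)$, and we let $L_t$ be the union of the spheres $S^{n-1}$ lying over its graph. It is a smooth solution of \eqref{LMCF} away from the roots. The next result deals with the roots. Its proof rests on the fact that, by \eqref{cone}, equation \eqref{slope} is a uniformly parabolic equation in $n$ variables.

\begin{proposition}\label{pole}
Let $w_0$ be an endpoint or a critical point which lies on the graph for all $t$ in an open interval $I$. Then each half of the graph ending at $w_0$ lifts, near $w_0$, to a smooth family of smooth Lagrangian discs for $t\in I$. If $I=(t_1,\infty)$, the resulting estimates are uniform for $t\geq t_1+1$.
\end{proposition}

\begin{proof}
We may take $w_0=0$ and consider the half over $0<x<\delta$, with $\delta$ small. There $|f|\leq Kx$, so by \eqref{cone} the coefficient $\lambda$ in \eqref{slope} is comparable to $x^{2-2/n}$. Put $x=r^n$, and regard $v=f_x$ as a function of $\xi\in\mathbb R^n$ with $r=|\xi|$. Then \eqref{slope} reads
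$$\partial_tv={\rm div}(\tilde\lambda\nabla v),\qquad\tilde\lambda=n^{-2}r^{2-2n}\lambda,$$
on a punctured ball, and $\tilde\lambda$ lies between two positive constants.

Because $n\geq2$, there are cutoff functions that vanish near $\xi=0$, tend to $1$, and have gradients tending to zero in $L^2$. Since $v$ is bounded, inserting them in the Caccioppoli inequality shows that $\nabla v$ is locally square integrable across $\xi=0$. Inserting them in the weak formulation shows that $v$ is a weak solution on the whole ball. By the De Giorgi-Nash theorem $v$ is H\"older continuous in $(\xi,t)$. The same is then true of $\mu:=f/x=\int_0^1v(\tau x,t)\,d\tau$, and $\mu=v$ at $r=0$.

In the coordinate $\zeta=w^{1/n}$ the curve is given by
$$\zeta=r(1+i\mu)^{\frac1n},\qquad\partial_r\zeta=(1+i\mu)^{\frac1n-1}(1+iv).$$
So $s/r$ and $\partial_rs$ are H\"older continuous, and they take the same non-zero value at $r=0$. The functions $u_1,\dots,u_n$ are coordinates on $X$ near the root, and our disc is parametrized by $\xi\mapsto(s/r)\xi$. The differential of this map is
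$$\frac sr\,{\rm Id}+\Big(\partial_rs-\frac sr\Big)\frac{\xi\xi^T}{r^2},$$
which is H\"older continuous in $(\xi,t)$ and injective at $\xi=0$.

Fix $t_0\in I$, and choose Darboux coordinates centered at the root in which the disc at time $t_0$ is tangent to $\mathbb R^n$. For $t$ near $t_0$ the discs are graphs of $d\varphi$, with $D^2\varphi$ H\"older continuous in space and time. The punctured ball is connected, so after adding a function of $t$ to $\varphi$, equation \eqref{LMCF} becomes $\partial_t\varphi=\theta$ there. By continuity this holds on the whole ball. The angle $\theta$ is a smooth function of the point, $D\varphi$ and $D^2\varphi$, and its linearization has the principal part of the Laplacian of the disc. Taking difference quotients and applying the Schauder estimates, we conclude that $\varphi$ is smooth.

The constants depend only on $K$, the fixed geometry, and a lower bound for the time elapsed since the start of $I$. This gives the last claim.
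\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) For each critical point, the set of times at which it lies on the graph is closed and does not contain $0$. Let $\mathcal T$ be the union of the boundaries of these sets. It is closed and nowhere dense. On an interval of its complement the graph contains a fixed set of critical points, which cut it into arcs. By Proposition \ref{pole} each arc lifts to a smooth sphere solving \eqref{LMCF}.

Two consecutive arcs enclose an angle in $(0,2\pi)$, measured in $D$. So the tangent planes of the two spheres at their common pole are $e^{i\phi_1}\mathbb R^n$ and $e^{i\phi_2}\mathbb R^n$, with $0<|\phi_1-\phi_2|<2\pi/n\leq\pi$. These planes are transverse.

The smooth solution of \eqref{LMCF} exists for a short time and is unique \cite{B}, hence $O(n)$-invariant. For small $t$ it defines a flow with $\kappa=0$, so it equals $L_t$ by Proposition \ref{contract}. It is then continued by $L_t$ until the graph first meets a critical point. At that time an orbit $S^{n-1}$ collapses to a point, so the smooth solution ends.

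(ii) Let $L_*$ lie over the graph of $f_*$. The critical points on this graph cut it into straight segments, which lift to special Lagrangian spheres. Theorem \ref{conv} gives Hausdorff convergence. Lemma \ref{interior} and Proposition \ref{pole} give smooth convergence away from the double points.

Lift $D$ to the universal cover of the complement of the roots. The metric completion of this cover is a ${\rm CAT}(0)$ space. By \eqref{corner}, the angle of the graph of $f_*$ at each of its critical points, measured in $D$, is at least $\pi$. So this graph lifts to the unique geodesic joining the endpoints of the lift of $\gamma_0$. It therefore depends only on $\Omega$ and the isotopy class of $\gamma_0$.

Suppose no two consecutive spheres of $L_*$ have the same phase, so that every critical point on the graph of $f_*$ is a corner. By Theorem \ref{conv}, for large $t$ the graph of $f(\cdot,t)$ contains these critical points and no others. Thus $\mathcal T$ is bounded, and Proposition \ref{pole} gives smooth convergence of each sphere.

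For the rate, let $d(x)$ be the distance from $x$ to the set consisting of $a$, $b$ and the corners of $f_*$. For large $t$ the function $g=f-f_*$ vanishes on this set, and the second term of $\mathcal J$ is zero. By \eqref{cone} we have $m\leq Cd^{-2}$ between the two graphs. Hardy's inequality gives
$$\mathcal J\leq C\int_a^b\frac{g^2}{d^2}\,dx\leq C'\int_a^bg_x^2\,dx.$$
By \eqref{dissipation}, $\mathcal J$ decays exponentially. Since $m$ is bounded below and $g$ is uniformly Lipschitz, so does $\sup|g|$. Interpolation with the uniform derivative bounds gives exponential convergence in every $C^k$ norm.

(iii) This follows from Theorem \ref{conv} and part (i).

(iv) Given a critical point $w_j$, choose a graph in $\mathcal M$ which passes through $w_j$ and through no other critical point. Its two halves define spheres $L'$ and $L''$, and $L_0$ is Hamiltonian isotopic to their graded connect sum, in one order or the other \cite{TY}. Up to the common factor ${\rm Vol}(S^{n-1})$, the periods of $L'$ and $L''$ are $Z_j'$ and $Z_j''$, and $\int_{L_0}|\Omega|$ is the length $\ell_0$ of the graph of $f_0$. So the hypothesis implies that no $j$ satisfies both
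\begin{equation}\label{TYcond}
\arg Z_j',\ \arg Z_j''\in(\inf\theta_0,\sup\theta_0)\qquad\text{and}\qquad|Z_j'|+|Z_j''|<\ell_0.
\end{equation}
This is all we use.

If $\theta_0$ is constant, the flow is stationary. Otherwise let $T\leq\infty$ be the first time at which the graph meets a critical point. On $[0,T)$ the flow is smooth, and
$$\partial_t\theta=\Delta\theta+\langle\nabla\log|\Omega|,\nabla\theta\rangle,\qquad\frac d{dt}\int_{L_t}|\Omega|=-\int_{L_t}|\nabla\theta|^2|\Omega|.$$
Let $\bar f$ be the limit of $f(\cdot,t)$ as $t\to T$. By the strong maximum principle, the angle of $\bar f$ lies in a compact subinterval of $(\inf\theta_0,\sup\theta_0)$. By the second formula, the graph of $\bar f$ has length less than $\ell_0$. If this graph contained a critical point $w_j$, then \eqref{TYcond} would hold. Hence $T=\infty$ and $\bar f=f_*$ is regular. Part (ii) now gives smooth convergence to a single sphere.

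(v) For $P=z^3-1$ the three roots are at equal distances in the metric $|dw|^2$. So no geodesic between two of them passes through the third, and the three geodesics bound a flat equilateral triangle. Take one side, choose $c$ so that it is horizontal, and form its slit strip $D$. The data is stable, and the opposite vertex gives a critical point $w_j$, say over $e$.

Choose $\tilde f_0\in\mathcal M$ passing through $w_j$ and no other critical point, with $\epsilon_j[\tilde\theta_0]_e<0$. Take it smooth away from $e$, and linear near $a$, near $b$, and on each side of $e$. Its two halves define almost calibrated symmetric spheres. Let them evolve separately by \eqref{LMCF}, and set $\tilde\kappa_e(t)=\int_0^t[\tilde\theta]_e\,ds$. For a short time $\epsilon_j[\tilde\theta]_e$ stays negative, so \eqref{state} holds. We obtain a flow with $\tilde\kappa_e(t_0)\neq0$ for some $t_0>0$.

Now choose a smooth regular $f_0\in\mathcal M$, linear near $a$ and $b$, such that the $m$-area between the graphs of $f_0$ and $\tilde f_0$ is less than $|\tilde\kappa_e(t_0)|$. It defines a stable almost calibrated symmetric sphere $L_0$. By Proposition \ref{contract} its flow has $\kappa_e(t_0)\neq0$, so a neck has pinched by time $t_0$. By part (iii), $L_t$ is again a single smooth sphere for all large $t$.
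\end{proof}

\end{document}
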